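# Goldstein's singularity is generic and cannot be continued

Claude

*Autonomous unpublished manuscript*

## Abstract

We classify separation for the stationary Prandtl equation with a smooth adverse pressure gradient and arbitrary monotone data. The wall shear vanishes like $(T-x)^{\ell/2}$ for an integer $\ell\ge1$, or else to infinite order. Infinite order is impossible when the pressure gradient is constant. Goldstein's law $\ell=1$ holds on an open dense set of separating data. For finite $\ell$, the solution can be continued past separation if and only if $\ell$ is even. In particular, a Goldstein singularity has no classical continuation, even with reversed flow.

## 1. Introduction

Consider
$$uu_x+vu_y-u_{yy}=-P(x),\qquad v=-\int_0^y u_x\,dy',\qquad u(x,0)=0,\tag{1.1}$$
with $u(0,\cdot)=u_0$ and $u(x,\infty)=U(x)$. We assume that $U$ and the pressure gradient $P=-UU'$ are smooth and positive on $[0,X)$. Let $\mathcal K$ be the set of $u_0\in C_b^4([0,\infty))$ with
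$$u_0(0)=0,\quad u_0'(0)>0,\quad u_0'\ge0,\quad u_0(\infty)=U(0),\quad u_0''(y)=P(0)+O(y^2).$$
We give $\mathcal K$ the $C^4_{\rm loc}$ topology, and write $\lambda(x)=u_y(x,0)$ for the wall shear.

We use Oleinik's theory in the following form ([OS, Theorem 2.1.1], [MS]; see [DM, §1.1] and [SWZ, §2]).

* Each $u_0\in\mathcal K$ has a maximal solution on an interval $[0,T)$, $T\le X$. It satisfies $\lambda>0$ and $u_y\ge0$.
* On each closed strip $0\le x\le T'<T$, the functions $u,u_y,u_{yy}$ are bounded and continuous, and $u_x$ is continuous.
* If $T<X$, then $u_y$ has no positive lower bound on any set $\{T-\delta<x<T,\ \int_0^yu\le\delta\}$.

We say that the solution *separates* if $T<X$.

### Previous results

Goldstein [G] predicted formally that $\lambda\sim C\sqrt{T-x}$ and that in general the solution cannot be continued past $T$; see also [St]. The local structure at separation is Open Problem 5 of [OS].

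* Matsui and Shirota [MS] proved that separation occurs. Caffarelli and E announced a compactness result at separation for data with $u_0^2\ge\frac32u_0'\int_0^yu_0$ (see [E]).
* Dalibard and Masmoudi [DM] proved the square-root law for $P=1$ and well-prepared data with small $\lambda(0)$.
* For general monotone data, the best known bound is $\lambda\le C(T-x)^{1/4}$, due to Shen, Wang and Zhang [SWZ].
* For $P=1$ and each $\ell\ge1$, Duong, Ghoul, Iyer and Maekawa [DGIM] constructed a solution with $\lambda\sim C(T-x)^{\ell/2}$. They proved that their solution with $\ell=1$ is stable, and left open whether exponents such as $3/4$ or $5/4$ occur.
* Motivated by the continuation problem, Iyer and Masmoudi [IM] constructed reversed flows near the Falkner–Skan profiles. These flows live on intervals that contain no separation point.

### New results

**Theorem 1 (classification).** *Let $u_0\in\mathcal K$, and suppose the solution separates at $T$. Then $u=\lambda y+\frac12Py^2+O(\lambda y^2+y^3)$ near $(T,0)$, and $u(x,\cdot)$ tends to a profile $u^*$ as $x\uparrow T$. Either there are an integer $\ell\ge1$ and $c_*>0$ with*
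$$\lambda(x)^2=c_*(T-x)^\ell\big(1+O((T-x)^{1/20})\big),\tag{1.2}$$
*or $\lambda=O((T-x)^k)$ for every $k$, in which case we put $\ell=\infty$. If $\ell=1$, then*
$$u^*(y)=\tfrac12P(T)y^2-\tfrac1{48}c_*y^4+o(y^4).$$

*If $P$ is constant and $X=U(0)^2/(2P)$, then every solution separates and $\ell$ is finite. Moreover, $\ell$ is at most the number of sign changes of $(u_0')^2-2Pu_0$.*

Below, $w_0$ denotes $u_0^2$ as a function of $\psi=\int_0^yu_0$.

**Theorem 2 (genericity).**

*(a) The set of data that separate with $\ell=1$ is open in $\mathcal K$ and dense in the set of separating data. On this set, $T$ and $c_*$ are continuous.*

*(b) Let $(u_0^\sigma)$ be a one-parameter family in $\mathcal K$. Suppose $w_0^{\sigma'}-w_0^\sigma\ge(\sigma'-\sigma)\chi$ for $\sigma<\sigma'$, where $\chi\ge0$ is continuous and not identically zero. Then the set of $\sigma$ that separate with $2\le\ell\le\infty$ has Hausdorff dimension at most $4/7$.*

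*(c) Suppose $P'\ge0$, and either $u_0''\le P(0)$ or $u_0^2\ge\frac32u_0'\int_0^yu_0$. If the solution separates, then $\ell=1$.*

Part (c) covers the data of [DM] and those of Caffarelli and E, with no smallness assumption.

A *continuation* is a function $\hat u$ on some rectangle $[T,T+\delta]\times[0,y_1]$ such that:

* $\hat u$ and $\hat u_y$ are continuous, and $\hat u(T,\cdot)=u^*$;
* for $x>T$, $\hat u_x$ and $\hat u_{yy}$ are continuous and (1.1) holds.

No sign condition is imposed, and no condition is imposed at $y=y_1$ or $x=T+\delta$. The normal velocity may be unbounded as $x\downarrow T$.

**Theorem 3 (continuation).** *Suppose the solution separates with $\ell<\infty$. If $\ell$ is odd, there is no continuation. If $\ell$ is even, there is a continuation defined for all $y\ge0$, with $\hat u(x,\infty)=U(x)$ and with positive wall shear for $x>T$.*

Theorems 2 and 3 prove both of Goldstein's predictions. With a prescribed smooth pressure, no classical reversed flow can be attached to a Goldstein singularity. The case $\ell=2$ corresponds to marginal separation [SSK]. We do not treat non-monotone data. For non-constant $P$, we show that $\ell=\infty$ is non-generic but do not exclude it.

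### Method

The main observation is the bound $|u_{yy}-P|\le Ku_y$, valid up to separation. It makes $u_y^2-2Pu$, as a function of $(x,u)$, an approximate solution of a Bessel heat equation with a Neumann condition. The rates (1.2) come from the polynomial solutions of that equation.

We adapt several known ideas: blow-up proofs of Schauder estimates [Si], the Caccioppoli argument for ancient solutions [CM], Karlin–McGregor determinants [KM], and genericity along monotone families [FRS]. A classification of similar type for a viscous Hamilton–Jacobi equation was obtained by other methods in [MiS]. For maximum principles and the Krylov–Safonov, Schauder and $W^{2,1}_p$ estimates, see [L].

## 2. The basic estimate

Use the von Mises variables $\psi=\int_0^yu$ and $w(x,\psi)=u^2$. Then
$$w_x=\sqrt w\,w_{\psi\psi}-2P,\qquad w_\psi=2u_y,\qquad w_x=2(u_{yy}-P).\tag{2.1}$$
The function $w$ is smooth for $x,\psi>0$. On strips $x\le T'<T$ we have $w\asymp\min(\psi,1)$ and $w_x=2(uu_x+vu_y)=O(\psi^{1/2})$. Put
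$$\mathcal L_{\hat w}=\partial_x-\sqrt{\hat w}\,\partial_\psi^2-\frac{w_{\psi\psi}}{\sqrt w+\sqrt{\hat w}},\qquad \mathcal L=\mathcal L_w .$$
If $\hat w$ is another solution, then $\mathcal L_{\hat w}(\hat w-w)=0$. Direct computation gives
$$\begin{gathered}\mathcal Lw_\psi=0,\qquad \mathcal Lw_x=-2P',\\ \mathcal L(w-\tfrac14\psi w_\psi)=-2P,\qquad \mathcal L(w-\tfrac34\psi w_\psi-xw_x)=2xP'.\end{gathered}\tag{2.2}$$
Fix a smooth $\phi>0$ on $(0,\infty)$, equal to $\psi-\psi^{5/4}$ near $0$ and to $1$ for large $\psi$.

**Lemma 1.** *Let $\hat w\asymp\min(\psi,1)$ on a strip $0\le x\le T'<T$.*

*(i) $\mathcal L_{\hat w}(e^{kx}\phi)\ge1$ for large $k$, depending only on $\sup|u_{yy}|$ and the constants in $w,\hat w\asymp\min(\psi,1)$.*

*(ii) If $\mathcal L_{\hat w}Z\ge0$, $Z(0,\cdot)\ge0$ and $Z\ge-C(\psi^{1/2}+\psi)$, then $Z\ge0$.*

*Proof.* The zeroth-order coefficient is $O(1/\min(\psi,1))$. Near $0$, the term $-\sqrt{\hat w}\phi''\gtrsim\psi^{-1/4}$ dominates. Elsewhere $k\phi$ dominates. This proves (i).

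In the same way, $e^{kx}(\psi^{1/4}+\psi^2)$ is a supersolution. Adding any positive multiple of it makes $Z$ positive for small and for large $\psi$. The usual maximum principle then gives (ii). ∎

In particular, ordered data $w_0\le\hat w_0$ give ordered solutions.

The deficit $D=U^2-w\ge0$ is bounded and solves $D_x=\sqrt wD_{\psi\psi}$, with $\sqrt w\le U(0)$. By comparison, for each $\varepsilon>0$,
$$D\le\varepsilon+C_\varepsilon e^{U(0)x-\psi}.\tag{2.3}$$
Also $D\ge\delta e^{-U(0)\nu^2x}\sin\nu\psi$ on $[0,\pi/\nu]$ for suitable $\delta,\nu>0$. Since $D\le U^2$, **every solution separates if $U(x)\to0$ as $x\to X<\infty$.** This includes the case of constant $P$.

**Lemma 2.** *Let $T<X$. For each $x_0\in(0,T)$ and $\psi_1>0$ there is $K$ such that*
$$|w_x|\le Kw_\psi,\quad\text{that is,}\quad|u_{yy}-P|\le Ku_y,\qquad\text{on }[x_0,T)\times[0,\psi_1].\tag{2.4}$$
*Moreover, $w$ extends smoothly to $(0,T]\times(0,\infty)$ with $w,w_\psi>0$, and $\liminf_{x\uparrow T}\lambda=0$.*

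*Proof.* By (2.3), $w\ge U(T)^2/2$ for large $\psi$. There, interior estimates extend $w$ smoothly to $x=T$. The function $w_\psi\ge0$ solves $\mathcal Lw_\psi=0$ and is positive near the wall for $x<T$. By the strong maximum principle, it is positive for $0<x<T$, and also at $x=T$ for large $\psi$. We may assume that $\psi_1$ is large.

Let $k=\max_{[0,T]}|P'|/P$ and
$$Z_\pm=K'w_\psi-k(w-\tfrac14\psi w_\psi)\pm w_x .\tag{2.5}$$
By (2.2), $\mathcal LZ_\pm=2kP\mp2P'\ge0$. For large $K'$, we have $Z_\pm>0$ on the sides $x=x_0$ and $\psi=\psi_1$. On the wall, $Z_\pm=2K'\lambda>0$. So for $x\le T'<T$ the functions $Z_\pm$ are positive near the wall, and away from the wall the coefficients of $\mathcal L$ are bounded. Hence $Z_\pm\ge0$. This gives (2.4) with $K=K'+k\psi_1/4$.

Integrating (2.4) in $y$ gives
$$u_y\ge\lambda e^{-Ky}+\frac PK(1-e^{-Ky}).$$
Since $\psi\le U(0)y$, it follows that $w$ and $w_\psi$ are bounded below on compact subsets of $\{\psi>0\}$, uniformly up to $T$. Interior estimates give the extension. Finally $u_y\ge\min(\lambda,P/K)$, so the continuation criterion forces $\liminf\lambda=0$. ∎

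## 3. The expansion at a separation point

Let $T<X$. The change of variables $(x,y)\mapsto(P(T)x,P(T)^{1/2}y)$ lets us assume $P(T)=1$, which we do whenever convenient.

### Crocco variables

For $0<x<T$ and $0\le z<U(T)$, let $q(x,z)$ and $\Psi(x,z)$ be the values of $u_y^2$ and $\psi$ at the point where $u=z$. For a function $f(x,z)$ that is positive for $z>0$, define
$$\Psi[f]=\int_0^z\frac{s\,ds}{\sqrt{f(x,s)}},\qquad F[f]=\frac{P-f_z/2}{\sqrt f},\qquad R[f]=zf_x-ff_{zz}-f_z\Big(P-\frac{f_z}2\Big).$$
Differentiation gives
$$\partial_z\big(\partial_x\Psi[f]-F[f]\big)=-\tfrac12f^{-3/2}R[f].\tag{3.1}$$
We have $\Psi=\Psi[q]$, $q_z=2u_{yy}$ and $\Psi_x=-w_x/w_\psi$. Therefore
$$\Psi_x=F[q],\qquad R[q]=0,\qquad q(x,0)=\lambda^2,\qquad q_z(x,0)=2P.\tag{3.2}$$
By Lemma 2, $|F[q]|\le K$ on $[x_0,T)\times[0,z_0]$, where $z_0=U(T)/2$.

The constants in Lemma 3 and Proposition 5 depend only on the stated parameters, on $K$, on lower bounds for $T-x_0$, $z_0$ and $P$, and on bounds for $P$ and its derivatives. Let $Q_r=(T-r^2,T)\times[0,r]$.

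**Lemma 3.** *There is $r_0>0$ such that, on $Q_r$ with $r\le r_0$,*
$$|q_z-2|\le Cr^{1/2},\qquad |q-2z|\le Cr^{3/2},\qquad q\ge(2-Cr^{1/2})z\ge z.$$

*Proof.* From $|q_z-2P|\le2K\sqrt q$ and Gronwall's lemma, $q\le C(\lambda^2+z)$. Hence
$$|q-\lambda^2-2Pz|\le Cz\sqrt{\lambda^2+z}\le C\sqrt z\,(\lambda^2+2Pz).\tag{3.3}$$
For small $r$ and $T-r^2<x<T$, this yields
$$\Psi(x,r)=\int_0^r\frac{s\,ds}{\sqrt{\lambda(x)^2+2s}}+O(r^2).$$
Compare $x$ with points $x_n\uparrow T$ at which $\lambda(x_n)\to0$. Since $|\Psi_x|\le K$,
$$c\,r^{3/2}\min\Big(1,\frac{\lambda(x)^2}r\Big)\le\int_0^r\Big(\frac s{\sqrt{2s}}-\frac s{\sqrt{\lambda(x)^2+2s}}\Big)ds\le Cr^2.$$
So $\lambda(x)^2\le Cr^{3/2}$, and the claims follow. ∎

Thus $\lambda\to0$, and $\Psi(x,r)\asymp r^{3/2}$ for $T-r^2<x<T$. With Lemma 2, this shows that $q$ extends smoothly and positively to $x=T$ for $0<z<U(T)$. Dominated convergence in $y=\int_0^uq^{-1/2}dz$ gives the profile $u^*$, determined by
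$$y=\int_0^{u^*(y)}q(T,z)^{-1/2}dz.\tag{3.4}$$
The first expansion in Theorem 1 follows by integrating (2.4) twice.

### The model equation

Fix $N\ge1$. Choose
$$\bar q=\sum_{k=0}^Na_k(x)z^{2k+1},\qquad a_0=2P,\qquad R[\bar q]=O(z^{2N+2}).$$
This is possible because $R[\bar q]$ is even in $z$, and for $k\ge 1$ its $z^{2k}$ coefficient is $-(2k+1)(4k-1)Pa_k$ plus terms involving only $a_0,\dots,a_{k-1}$ and $a_{k-1}'$. The function $\bar q$ depends only on $P$ and $N$. If $P\equiv1$, then $\bar q=2z$ and $R[\bar q]=0$.

For any $h$,
$$R[\bar q+h]=R[\bar q]+zh_x-(\bar q+h)h_{zz}-\bar q_{zz}h+(\bar q_z+\tfrac12h_z-P)h_z.\tag{3.5}$$
Thus $H=q-\bar q$ satisfies
$$\mathcal AH:=zH_x-qH_{zz}+bH_z=\bar q_{zz}H-R[\bar q],\qquad H_z(x,0)=0.\tag{3.6}$$
Here $b=\frac12(q_z+\bar q_z)-P=1+O(r^{1/2})$ on $Q_r$, and $\bar q_{zz}=O(z)$.

With $t=x-T$, the limiting equation is $g_t=2g_{zz}-g_z/z$. Together with its zero-flux condition at $z=0$, it reads
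$$\Big[\int_0^zg(t,s)s^{-1/2}ds\Big]_{t=t_1}^{t=t_2}=2z^{-1/2}\int_{t_1}^{t_2}g_z(t,z)\,dt.\tag{3.7}$$
It has the polynomial solutions
$$p_j(t,z)=\sum_{k=0}^j\frac{j!}{(j-k)!}\,\frac{(-t)^{j-k}(-z^2)^k}{\prod_{i=1}^k2i(4i-3)}.$$
For example, $p_0=1$ and $p_1=-t-z^2/2$. The function $p_j(-1,z)$ is a multiple of the Laguerre polynomial $L_j^{(-3/4)}(z^2/8)$, so it has $j$ simple positive zeros. Let
$$\mathcal P_\beta=\operatorname{span}\{p_j:2j<\beta\},\qquad \mathcal C_L=(-L^2,0)\times[0,L].$$

**Lemma 4.** *Let $g$ and $g_z$ be continuous for $t<0<z$ and satisfy (3.7). Suppose $|g|\le CL^\beta$ on $\mathcal C_L$ for all $L\ge1$, where $\beta>0$ is not an even integer. Then $g\in\mathcal P_\beta$.*

*Proof.* Since $\mathcal P_\beta$ is finite-dimensional, we may first mollify $g$ in $t$, using earlier times only. Then each $f=\partial_t^kg$ is bounded on $\mathcal C_L$ and satisfies
$$2z^{-1/2}f_z=\int_0^zf_t\,s^{-1/2}ds.\tag{3.8}$$
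Hence $f_z=O(z)$, and integration by parts in the measure $dm=z^{-1/2}dz\,dt$ produces no term at $z=0$. Testing the equation with $\zeta^2f$ and $\zeta^2f_t$, for cutoffs $\zeta$, gives
$$\int_{\mathcal C_L}f_t^2\,dm\le CL^{-2}\int_{\mathcal C_{2L}}f_z^2\,dm\le CL^{-4}\int_{\mathcal C_{4L}}f^2\,dm.$$
Iterating and letting $L\to\infty$ shows that $g$ is a polynomial in $t$. By (3.8) and descending induction, its coefficients are even polynomials in $z$, determined by $g(\cdot,0)$. So $g$ is a combination of the $p_j$. The growth bound restricts $j$ to $2j<\beta$. ∎

**Proposition 5.** *Let $\frac32\le\gamma\le2N$ and $\gamma<\beta<\gamma+\frac18$, with $\beta$ not an even integer. Suppose $\sup_{Q_r}|H|\le Ar^\gamma$ for $r\le r_0$. Then there is $\pi\in\mathcal P_\beta$ with $\sup_{Q_r}|H-\pi|\le Cr^\beta$ for $r\le r_0$.*

*Proof.* Let $E(r)=\min_{\pi\in\mathcal P_\beta}\sup_{Q_r}|H-\pi|$, with minimizer $\pi_r$. Suppose that $E(\rho)\le B\rho^\beta$ for $r\le\rho\le r_0$. For $\rho\le\rho'\le2\rho$ in this range, the $p_j$ coefficient of $\pi_{\rho'}-\pi_\rho$ is $O(B\rho^{\beta-2j})$. Summing dyadically,
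$$\sup_{Q_\rho}|H-\pi_r|\le CB\rho^\beta\qquad(r\le\rho\le r_0).\tag{3.9}$$
It therefore suffices to bound $r^{-\beta}E(r)$ uniformly, since we can then let $r\to0$ in (3.9).

Suppose there is no such bound. Then there are solutions with the same constants, and radii $r_n\to0$, such that
$$B_n=r_n^{-\beta}E(r_n)\to\infty,\qquad E(\rho)\le2B_n\rho^\beta\quad(r_n\le\rho\le r_0).$$
Rescale $q,\bar q,H,\pi_{r_n}$ by $f\mapsto r_n^{-1}f(T+r_n^2t,r_nz)$, and call the results $q_n,\bar q_n,H_n,\pi_n$. This preserves (3.2), with $P$ replaced by $P(T+r_n^2t)$. Put
$$\varepsilon_n=r_n^{1/2},\qquad m_n=r_n^{\gamma-1},\qquad\delta_n=B_nr_n^{\beta-1},\qquad H_n=\pi_n+\delta_ng_n.$$
Then $\delta_n\le Am_n$ and $\varepsilon_n^{1/4}m_n=o(\delta_n)$. The coefficients of $\pi_n$ are $O(m_n)$. By (3.9), $|g_n|\le CL^\beta$ on $\mathcal C_L$ for $1\le L\le r_0/r_n$. Finally,
$$\operatorname{dist}_{L^\infty(\mathcal C_1)}(g_n,\mathcal P_\beta)=1.\tag{3.10}$$

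*Step 1: interior compactness.* Let $\mathcal A_n=z\partial_t-q_n\partial_z^2+b_n\partial_z$ be the rescaled operator. On each fixed $\mathcal C_L$, Lemma 3 gives $b_n=1+O(\varepsilon_n)$, $q_n\ge(2-C\varepsilon_n)z$, and
$$|q_n-2z|\le C\min(q_n,\varepsilon_n)\le C\varepsilon_n^{1/4}q_nz^{-1/4}.$$
Since $\partial_zp_j=O(z)$,
$$|\mathcal A_np_j|=|(2z-q_n)\partial_z^2p_j+(b_n-1)\partial_zp_j|\le C\varepsilon_n^{1/4}q_nz^{-1/4}.\tag{3.11}$$
By (3.6), $\mathcal A_nH_n=O(r_n^2m_nz)$. Consequently
$$|\mathcal A_ng_n|\le o(1)\,q_nz^{-1/4},\qquad\partial_zg_n(t,0)=0.\tag{3.12}$$
Away from $z=0$, the ratio $q_n/z$ tends to $2$ uniformly. By $W^{2,1}_p$ estimates, along a subsequence $g_n\to g$ and $\partial_zg_n\to g_z$ uniformly on each $\mathcal C_L\cap\{z\ge\rho\}$, $\rho>0$.

*Step 2: the limit.* We have $\Psi[q_n]-\Psi[\bar q_n]=-\int_0^z\omega_nH_n\,ds$, where
$$\omega_n=\frac{s}{\sqrt{q_n\bar q_n}\,(\sqrt{q_n}+\sqrt{\bar q_n})}=2^{-5/2}s^{-1/2}\big(1+O(\min(1,\varepsilon_n/s))\big).$$
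At fixed $z>0$ we have $\partial_zH_n=O(m_n)$. Hence
$$\Psi[q_n]-\Psi[\bar q_n]=-2^{-5/2}\int_0^zH_ns^{-1/2}ds+O(\varepsilon_n^{1/2}m_n),$$
$$F[q_n]-F[\bar q_n]=-2^{-3/2}z^{-1/2}\partial_zH_n+O(\varepsilon_nm_n).$$
The quantity $\partial_t\Psi[\bar q_n]-F[\bar q_n]$ vanishes at $z=0$, so by (3.1) it is $O(r_n^{2N+2})$. Integrating (3.2) in $t$, we find that $H_n$ satisfies (3.7) up to an error $o(\delta_n)$. Since $\pi_n$ satisfies (3.7) exactly, so does $g$. Lemma 4 gives $g\in\mathcal P_\beta$.

*Step 3: convergence up to the wall.* By (3.11), the functions $f_n=g_n-g$ also satisfy (3.12). They are bounded by some $C_0$ on $\mathcal C_2$. Fix $\rho,\eta\in(0,1)$, put $\mu=\rho^{-7/4}/10$, and define on $[-3,0)\times[0,\rho]$
$$V=(C_0e^{-\mu(t+3)}+\eta)\,\varphi,\qquad\varphi=2-(z/\rho)^{7/4}.$$
For large $n$ we have $b_nz\le\frac58q_n$, so
$$\mathcal A_n\varphi=\tfrac74\rho^{-7/4}z^{-1/4}\big(\tfrac34q_n-b_nz\big)\ge2\mu q_nz^{-1/4}\ge\mu z\varphi.$$
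Hence, for large $n$, $\mathcal A_n(V\pm f_n)\ge\mu\eta q_nz^{-1/4}$, and $V\pm f_n\ge0$ on $t=-3$ and on $z=\rho$.

Fix such an $n$ and $t_1<0$. For $t\le t_1$, the function $q_n$ has a positive lower bound. So $V\pm f_n-\eta'z$ is a strict supersolution there for small $\eta'>0$. Its $z$-derivative at $z=0$ is negative, so its minimum lies on $t=-3$ or $z=\rho$. Letting $\eta'\to0$ gives $|f_n|\le V$. With Step 1,
$$\limsup_n\ \sup_{\mathcal C_1}|g_n-g|\le2C_0e^{-2\mu}+2\eta.$$
Letting $\rho,\eta\to0$ contradicts (3.10). ∎

### Proof of Theorem 1 for general $P$

By Lemma 3, Proposition 5 applies with $\gamma=3/2$. In each application $\pi=O(r^\gamma)$ on $Q_r$, so $\pi$ contains only those $p_j$ with $\gamma\le2j<\beta$. If $\pi=0$, replace $\gamma$ by $\beta$ and repeat.

After finitely many steps, either $H=O(r^{2N})$ on $Q_r$ with no nonzero $\pi$ having appeared, or $\pi=c_*p_\ell$ with $c_*\ne0$ and $1\le\ell\le N$. In the second case, one more application with $\gamma=2\ell$ gives
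$$\sup_{Q_r}|H-c_*p_\ell|\le Cr^{2\ell+1/10}.\tag{3.13}$$
At $z=0$ this is (1.2), and $c_*>0$ because $\lambda^2>0$. At $x=T$ it gives
$$q(T,z)=\bar q(T,z)+2\alpha z^{2\ell}(1+o(1)),\qquad\operatorname{sign}\alpha=(-1)^\ell.\tag{3.14}$$
For $\ell=1$ we have $2\alpha=-c_*/2$, and (3.4) gives the stated expansion of $u^*$. If the first case occurs for every $N$, then $\ell=\infty$. ∎

We record two consequences. Taking $N=2$,
$$2\le\ell\le\infty\quad\Longrightarrow\quad\sup_{Q_r}|q-\bar q|\le Cr^4.\tag{3.15}$$
Taking $N=1$ and the exponents $1.5,1.6,\dots,1.9,2.02$, we get
$$|\lambda(x)^2-c(T-x)|\le C(T-x)^{1.01}\qquad(0<T-x<r_0^2).\tag{3.16}$$
Here $c\ge0$, with $c>0$ exactly when $\ell=1$. The constants $C,r_0$ in (3.16) are uniform in the sense stated before Lemma 3.

## 4. Constant pressure gradient

We use Sturm's theorem [A] in the following form. Let $g\not\equiv0$ solve $g_x=ag_{\xi\xi}+a'g_\xi$ on a compact interval for $x>x_1$, with smooth coefficients $a>0$ and $a'$. Suppose $g$ is continuous up to $x=x_1$, and that on each lateral side it either vanishes identically or never vanishes. Then for $x>x_1$ the number of interior zeros is finite, and is at most the number of sign changes of $g(x_1,\cdot)$. The zeros are simple except at a discrete set of $x$.

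Let $P\equiv1$. Then $H=q-2z=u_y^2-2u$ satisfies $\mathcal AH=0$.

**The order is finite.** Since $w(T,\cdot)$ is bounded, $w_\psi(T,\cdot)$ takes arbitrarily small values at large $\psi$. So $H(x,z_1)<0$ for some $z_1<U(T)$ and all $x$ near $T$. Since $H(x,0)>0$, there is a smooth curve $\Gamma$ with
$$0<\Gamma(x)\le\tfrac14\sqrt{T-x},\qquad H(x,\Gamma(x))>0.$$
Apply Sturm's theorem on $\Gamma(x)\le z\le z_1$, after flattening this domain. We find $x_1<T$ with
$$H(x_1,z)=\omega(z)\Pi(z)\quad\text{on }[\Gamma(x_1),z_1],$$
where $\omega$ is smooth and positive and $\Pi$ is a polynomial of degree $n$ with $n$ simple interior zeros.

Put $g_0=H$. For $1\le i\le n$, let $g_i$ solve $\mathcal Ag_i=0$ on this domain for $x_1<x<T$, with zero lateral values and
$$g_i(x_1,z)=\omega(z)(z-\Gamma(x_1))(z_1-z)z^{i-1}.$$
These functions are bounded, by the maximum principle.

Every nontrivial combination $\sum c_ig_i$ has at most $n$ sign changes at $x_1$. This is clear if $c_0=0$. If $c_0\ne0$, the combination is $\omega$ times a polynomial of degree at most $n+1$, and its endpoint values show that the number of sign changes has the parity of $n$. By Sturm's theorem, the combination has at most $n$ interior zeros at each later $x$. Therefore
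$$\Delta(x,\zeta)=\det\big(g_i(x,\zeta_j)\big)_{0\le i,j\le n}$$
does not vanish on the connected set $\{x_1<x<T,\ \Gamma(x)<\zeta_0<\dots<\zeta_n<z_1\}$. It solves
$$\Delta_x=\sum_{j=0}^n\Big(\frac{q(x,\zeta_j)}{\zeta_j}\,\partial_{\zeta_j}^2-\frac{b(x,\zeta_j)}{\zeta_j}\,\partial_{\zeta_j}\Big)\Delta .$$

Let $Y_r=(T-r^2;\,r,2r,\dots,(n+1)r)$. After parabolic rescaling by $r$, the arc $\{Y_s:r/2\le s\le r\}$ is fixed. By Lemma 3, it has a fixed neighbourhood in which the equation is uniformly parabolic with bounded coefficients. The Harnack inequality gives $|\Delta(Y_{r/2})|\ge c|\Delta(Y_r)|$ for small $r$. So, for some $M$ and all small dyadic $r$,
$$cr^M\le|\Delta(Y_r)|\le C\sup_{Q_{(n+2)r}}|H|.$$
Since $\bar q=2z$ for every $N$, the case $\ell=\infty$ would give $H=O(r^{2N})$ for all $N$. Hence $\ell<\infty$.

**The bound on $\ell$.** By (3.13), $H(x,\cdot)$ has at least $\ell$ sign changes for $x$ near $T$. In von Mises variables, $H$ solves a parabolic equation without zeroth-order term for $x,\psi>0$, and it is continuous up to $x=0$. On each strip $x\le T'<T$, it is positive near the wall. It is negative for large $\psi$, because $u_y\to0$ by (2.3) and the bound on $u_{yy}$. By Sturm's theorem, $(u_0')^2-2u_0$ has at least $\ell$ sign changes. This completes the proof of Theorem 1. ∎

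## 5. Perturbing the data

**Lemma 6.** *Let $w$ separate at $T$, and let $\chi\ge0$ be continuous and not identically zero. There is $\kappa>0$ with the following property. If $w\le\hat w\le U(0)^2$, $Z\ge0$, $\mathcal L_{\hat w}Z\ge0$ and $Z(0,\cdot)\ge\chi$, then $Z\ge\kappa\psi$ on $(T-\kappa,T)\times[0,\kappa]$.*

*Proof.* By Lemma 3, $w_{\psi\psi}\ge0$ and $\sqrt w\ge\psi^{2/3}$ near $(T,0)$. So for a small $\theta>0$,
$$Z_x\ge aZ_{\psi\psi},\qquad a=\sqrt{\hat w}\ge\psi^{2/3},\qquad\text{on }[T-3\theta,T)\times(0,\theta^3].$$
On compact $\psi$-intervals in $(0,\infty)$, the operator $\mathcal L_{\hat w}$ is uniformly parabolic with bounded coefficients, uniformly in $x<T$ and in $\hat w$. The barrier proof of the strong maximum principle gives $Z\ge\varepsilon$ on $[T-3\theta,T)\times\{\theta^3\}$, with $\varepsilon=\varepsilon(w,\chi)>0$.

For $x_2\in(T-\theta,T)$, consider
$$f=\psi^{4/3}+(x-x_2+\theta)\psi\qquad\text{on }[x_2-2\theta,x_2]\times[0,\theta^3].$$
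It satisfies $f_x=\psi\le\frac49\le af_{\psi\psi}$. It is nonpositive initially, zero on the wall, and at most $2\theta^4$ on $\psi=\theta^3$. Hence $Z\ge\varepsilon f/(2\theta^4)$, and $Z(x_2,\psi)\ge\varepsilon\psi/(2\theta^3)$. ∎

**Proof of Theorem 2(c).** Take $Z=-w_x$ in the first case and $Z=w-\frac34\psi w_\psi-xw_x$ in the second. Then $Z(0,\cdot)$ is nonnegative and not identically zero, and $\mathcal LZ\ge0$ by (2.2). Lemmas 1 and 6 give $Z(T,\psi)\ge\kappa\psi$ for small $\psi$.

Since $w(T,\psi)\asymp\psi^{4/3}$, in both cases $w_x(T,\psi)\le-c\psi$. As $w_x=q_z-2P$, integration gives $q(T,z)\le2z-c'z^{5/2}$. If $\ell\ge2$, then (3.15) gives $q(T,z)=2z+O(z^3)$, a contradiction. ∎

**Proof of Theorem 2(b).** Here we do not normalize $P$. Take $N=2$, and recall that $\bar q$ does not depend on $\sigma$. By Lemma 3 and (3.15), the exceptional set is the union of the sets $E_m$, $m\ge1$, of its elements $\sigma$ for which:

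* Lemma 6 holds for $w^\sigma$ with $\kappa=1/m$;
* $|q^\sigma-\bar q|\le mr^4$ and $z/m\le q^\sigma\le mr$ on $(T_\sigma-r^2,T_\sigma)\times[0,r]$, for all $r\le1/m$.

Let $\sigma<\sigma'$ lie in $E_m$. By comparison, $T_\sigma\le T_{\sigma'}$. Suppose $T_{\sigma'}-T_\sigma<r^2$, with $r$ small in terms of $m$. Take $x<T_\sigma$ close to $T_\sigma$, and put $\psi=\Psi^\sigma(x,r)$ and $\psi'=\Psi^{\sigma'}(x,r)$. With constants depending only on $m$,
$$\psi'\asymp r^{3/2},\qquad0\le\psi-\psi'\le Cr^4\int_0^rs^{-1/2}ds\le Cr^{9/2}.$$
Apply Lemma 6 to $(w^{\sigma'}-w^\sigma)/(\sigma'-\sigma)$, and use $w^\sigma_\psi=2\sqrt{q^\sigma}\le Cr^{1/2}$:
$$\frac{(\sigma'-\sigma)\psi'}m\le w^{\sigma'}(x,\psi')-w^\sigma(x,\psi')=w^\sigma(x,\psi)-w^\sigma(x,\psi')\le Cr^5.$$
Hence $|\sigma'-\sigma|\le C|T_{\sigma'}-T_\sigma|^{7/4}$ whenever the two separation points are close. So $E_m$ is the image of a subset of $\mathbb R$ under a locally $\frac74$-Hölder map, and has dimension at most $4/7$. ∎

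**Density in Theorem 2(a).** Let $u_0$ separate. Choose a nonzero $\chi\ge0$ in $C_c^\infty(0,\infty)$, supported where $w_0'>0$. For small $|\sigma|$, the function $w_0+\sigma\chi$ defines a datum $u_0^\sigma\in\mathcal K$. It equals $u_0$ near the wall, is a translate of $u_0$ for large $y$, and tends to $u_0$ as $\sigma\to0$. For $\sigma<0$, comparison gives $T_\sigma\le T$, so it separates. By (b), $\ell=1$ for almost every such $\sigma$. ∎

**Lemma 7.** *Let $u_0$ separate at $T$, and let $u_0^n\to u_0$ in $\mathcal K$. Then $\liminf T_n\ge T$, and $w_n\to w$, $\lambda_n\to\lambda$ uniformly on strips $x\le T'<T$. Given $x_0\in(0,T)$ and $\psi_1$, there are $K,\delta>0$ such that, for large $n$,*
$$|\partial_xw_n|\le K\partial_\psi w_n\qquad\text{on }[x_0,\min(T_n,T+\delta))\times[0,\psi_1].\tag{5.1}$$

*Proof.* The data $w_0^n$ converge in $C^1_{\rm loc}$, are monotone, and have the same limit at infinity. So $|w_0^n-w_0|\le\varepsilon_n\phi$ with $\varepsilon_n\to0$. As long as $x\le T'$ and $w/2\le w_n\le2w$, Lemma 1 gives $|w_n-w|\le\varepsilon_ne^{kx}\phi$. By continuity, for large $n$ this persists up to $\min(T',T_n)$. It gives $|\lambda_n-\lambda|\le C\varepsilon_n$, and hence $T_n>T'$. By Schauder estimates, the first derivatives of $w_n$ converge on compact subsets of $[0,T)\times(0,\infty)$.

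We may assume $\psi_1$ is large. The bound (2.3) is uniform in $n$. So the $w_n$ are uniformly smooth near $\psi=\psi_1$ for $x_0\le x<\min(T_n,T+\delta)$, and $\partial_\psi w_n\ge c>0$ there if $\delta$ is small.

Choose $\psi_0$ with $w_0'>0$ on $[0,\psi_0]$. Apply the maximum principle to the functions (2.5) built from $w_n$, first on $[0,x_0]\times[0,\psi_0]$ and then on the rectangle in (5.1). The preceding bounds allow the same $K'$ for all large $n$. ∎

## 6. Continuation and openness

Let $\ell<\infty$, take $N=\ell$, and let $\alpha$ be as in (3.14). For $x$ near $T$, on both sides of $T$, put
$$\tilde q=\bar q+\alpha z^{2\ell},\qquad\tilde\tau=\sqrt{\tilde q},\qquad\tilde\Psi=\Psi[\tilde q].$$
By (3.5), $R[\tilde q]=-2\ell(4\ell-3)P\alpha z^{2\ell-1}+O(z^{2\ell})$. Also $\tilde\Psi_x-F[\tilde q]$ vanishes at $z=0$. By (3.1) and (3.14), for small $z>0$ both quantities
$$\tilde\Psi_x-\Big(\frac P{\tilde\tau}-\tilde\tau_z\Big)\qquad\text{and}\qquad\tilde\Psi(T,z)-\Psi(T,z)\qquad\text{have the sign }(-1)^\ell.\tag{6.1}$$

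### Odd order

**Lemma 8.** *Let $\ell$ be odd. For each small $\rho>0$ there is $\eta_0>0$, and then for each small $\theta>0$ there is $\eta>0$, with the following property. Let $\hat u$ solve (1.1) on a rectangle $[T,T+2\theta]\times[0,y_1]$, with the regularity of a continuation, and put $\hat\psi=\int_0^y\hat u$. Then the following cannot all hold:*

1. *$\hat u_+=\max(\hat u,0)$ is nondecreasing in $y$, and $\hat u(\cdot,y_1)>\rho$;*
2. *$\hat\psi\ge\Psi(T,\hat u)-\eta$ where $x=T$ and $0\le\hat u\le\rho$;*
3. *$\hat\psi\ge\Psi(T,\rho)-\eta_0$ where $\hat u=\rho$.*

*Proof.* Take $\rho$ so small that (6.1) holds and $\tilde\tau_z>1$ for $0<z\le\rho$. Put $\eta_0=\frac12(\Psi-\tilde\Psi)(T,\rho)>0$. Take $\theta$ so small that $\tilde\Psi(x,\rho)<\Psi(T,\rho)-\eta_0$ on $[T,T+2\theta]$. For $\mu>0$, set
$$\Theta(x,z)=(1+\mu)\tilde\Psi(x,z)+\mu(x-T-\theta).$$
For small $\mu$,
$$\Theta(x,\rho)<\Psi(T,\rho)-\eta_0,\qquad\Theta(T,z)\le\Psi(T,z)-\tfrac12\mu\theta.$$
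The second inequality is immediate where $\tilde\Psi\le\theta/2$, and elsewhere $\Psi-\tilde\Psi$ has a positive lower bound. Fix such a $\mu$ and put $\eta=\mu\theta/2$. With $\tau=z/\Theta_z=\tilde\tau/(1+\mu)$, (6.1) gives
$$\frac P\tau-\tau_z-\Theta_x\ge\Big(1+\mu-\frac1{1+\mu}\Big)\tilde\tau_z-\mu>0.\tag{6.2}$$

Suppose conditions 1–3 hold. Consider $f=\hat\psi-\Theta(x,\hat u)$ on the compact set
$$\Sigma=\{(x,y):\ \hat u(x,y)\le\rho,\ \ \hat u(x,\cdot)\ge0\text{ on }[y,y_1]\}.$$
At the largest zero of $\hat u(T+2\theta,\cdot)$, condition 1 gives $\hat\psi\le0$, so $f\le-\mu\theta$. Thus $f$ has a negative minimum. By conditions 2 and 3, the minimum point has $x>T$ and $\hat u<\rho$.

*Case $\hat u=0$.* Increase $y$ by a small $h>0$, which stays in $\Sigma$. If $\hat u_y>0$, then $\hat\psi$ increases by $O(h^2)$, while $\Theta(x,\hat u)$ increases by at least $ch^{3/2}$. If $\hat u_y=0$, the equation gives $\hat u_{yy}=P$. The two increments are then $Ph^3/6$ and $(1+\mu)Ph^3/6$, up to $o(h^3)$. Either way $f$ decreases, a contradiction.

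*Case $0<\hat u<\rho$.* By condition 1, all nearby points of the rectangle lie in $\Sigma$. We have $f_y=\hat u(1-\hat u_y/\tau)$. The conditions $f_y=0$ and $f_{yy}\ge0$ give $\hat u_y=\tau$ and $\hat u_{yy}\le\tau\tau_z$. Therefore
$$f_x=-\frac{\hat u\hat u_x+\hat v\hat u_y}\tau-\Theta_x=\frac{P-\hat u_{yy}}\tau-\Theta_x\ge\frac P\tau-\tau_z-\Theta_x>0.$$
This is impossible at a minimum with $x>T$. ∎

**Proof of Theorem 3 for odd $\ell$.** Let $\hat u$ be a continuation. By (3.4), after shrinking $\delta$ we have $\hat u>0$ and $\hat u_y>0$ on $y=y_1$. We claim that $\hat u_+$ is nondecreasing in $y$.

Otherwise, for some $\varepsilon>0$, the function
$$G=\hat u_+(x,y)^2-\hat u_+(x,y')^2-\varepsilon(x-T),\qquad0\le y\le y'\le y_1,$$
has a positive maximum. At this maximum, $x>T$, $0<y<y'<y_1$ and $\hat u(x,y)>0$.

The point $y$ is a local maximum of $\hat u(x,\cdot)$, so the equation gives $\partial_x\hat u_+^2=2(\hat u_{yy}-P)\le-2P$ there. At $y'$ there are two possibilities. Either $\hat u\le0$, and then $\partial_x\hat u_+^2=0$, or $\hat u$ has a positive local minimum. In both cases $\partial_x\hat u_+^2\ge-2P$ at $y'$. Hence $G_x\le-\varepsilon$, which is impossible at a maximum with $x>T$. This proves the claim.

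Now apply Lemma 8 with $\rho<u^*(y_1)$. Condition 2 holds because $\hat u(T,\cdot)=u^*$. For small $\theta$, conditions 1 and 3 hold by the claim and by continuity. This is a contradiction. ∎

**Openness and continuity in Theorem 2(a).** Let $\ell=1$ and $u_0^n\to u_0$. Suppose that $T_n>T+2\theta$ along a subsequence, where we may take $\theta>0$ as small as we like. By Lemma 7, $|\partial_x\Psi_n|\le K$ on $[x_0,T+2\theta]\times[0,z_0]$, and $\Psi_n(x,\cdot)\to\Psi(x,\cdot)$ uniformly on $[0,z_0]$ for $x_0\le x<T$. Hence $\Psi_n(T,\cdot)\to\Psi(T,\cdot)$ uniformly, and
$$\Psi_n(x,\rho)\ge\Psi(T,\rho)-2K\theta-o(1)\qquad(T\le x\le T+2\theta).$$
If $2K\theta<\eta_0$, this contradicts Lemma 8 for large $n$. Thus $T_n\to T$.

By (5.1), the estimate (3.16) holds for $u_n$ with uniform constants:
$$\Big|\frac{\lambda_n(x)^2}{T_n-x}-c_n\Big|\le C(T_n-x)^{0.01}.$$
Let $n\to\infty$ and then $x\uparrow T$. We obtain $c_n\to c_*>0$. So $u_n$ has $\ell=1$ for large $n$. This completes the proof of Theorem 2. ∎

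### Even order

**Proof of Theorem 3 for even $\ell$.** Define $\tilde w$ by $\tilde w(x,\tilde\Psi(x,z))=z^2$. Then $\tilde w_\psi=2\tilde\tau$ and $\sqrt{\tilde w}\,\tilde w_{\psi\psi}=\tilde q_z>0$. By (6.1), for $x$ near $T$ and $0<\psi\le\psi_0$ with $\psi_0$ small,
$$\tilde w_x\le\sqrt{\tilde w}\,\tilde w_{\psi\psi}-2P,\qquad\psi^{4/3}\le\tilde w\le C\psi^{4/3},\qquad\tilde w(T,\psi)<w(T,\psi).$$

*Approximation from above.* Let $w_n$ have data $w_0+\chi/n$, with $\chi$ as in the density proof. Then $w_n\ge w$, and Lemma 6 gives $\lambda_n\ge\kappa/(2n)$ for $x<T$ near $T$. Hence $T_n>T$.

Work on $T\le x<\min(T_n,T+\delta)$. By (5.1), $w_n(x,\psi_0)\ge w(T,\psi_0-K\delta)$. This exceeds $\tilde w(x,\psi_0)$ if $\delta$ is small. Also $w_n>\tilde w$ for small $\psi>0$, locally uniformly in $x$, because $\lambda_n>0$. The maximum principle gives $W=w_n-\tilde w\ge0$. Since $\tilde w_{\psi\psi}>0$, it follows that
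$$W_x\ge\sqrt{w_n}\,W_{\psi\psi},\qquad\sqrt{w_n}\ge\psi^{2/3},\qquad W(T,\cdot)\ge(w-\tilde w)(T,\cdot)>0.$$
The two barriers in the proof of Lemma 6 apply to $W$. For each small $\theta>0$ they give $\kappa_\theta>0$, independent of $n$, such that
$$w_n\ge\kappa_\theta\psi\qquad(x\ge T+2\theta,\ \psi\le\theta^3).\tag{6.3}$$
So $\lambda_n$ cannot tend to zero at a point of $(T,T+\delta]$. Therefore $T_n>T+\delta$.

*The limit.* The $w_n$ decrease to a function $\hat w$, which equals $w$ for $x\le T$ and satisfies $\hat w\ge c\min(\psi,1)^{4/3}$. By interior estimates, $\hat w$ is a smooth solution of (2.1) for $x,\psi>0$. By (2.3), it tends to $U^2$ at infinity.

*Regularity at the wall.* By (5.1), $\partial_z\sqrt{q_n}\ge-K$. Together with the interior bounds at $\psi=\psi_1$, this bounds $\partial_\psi w_n$ uniformly on $\psi\le\psi_1$. By (5.1), it also bounds $\partial_xw_n$ and $\partial_y^2u_n$.

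Let $\zeta(x)$ be a smooth cutoff vanishing for $x\le T+2\theta$, and let $\mathcal L_n$ be the linearized operator at $w_n$. By (2.2), $\mathcal L_n(\zeta\partial_xw_n)=O(1)$. In view of (6.3), the argument of Lemma 1 on $[0,\psi_1]$ gives $|\zeta\partial_xw_n|\le C_\theta\phi$. Thus $\hat w\asymp\psi$ and $\hat w_x=O(\psi)$ near the wall, locally uniformly for $x>T$.

Return to physical variables by $y=Y(x,\psi)=\int_0^\psi\hat w^{-1/2}$ and $\hat u=\sqrt{\hat w}$. The map $Y$ is continuous up to $x=T$, by dominated convergence. So $\hat u$ and $\hat u_y$ are continuous for $y>0$, and also up to the wall because $\hat u_{yy}$ is bounded there. For $x>T$,
$$Y_x=-\frac12\int_0^\psi\frac{\hat w_x}{\hat w^{3/2}}=O(\psi^{1/2}),\qquad\hat u_x=\frac{\hat w_x}{2\hat u}-\hat u_yY_x,\qquad\hat u_{yy}=P+\frac{\hat w_x}2.$$
Hence $\hat u_x$ and $\hat u_{yy}$ are continuous up to the wall, and (1.1) holds. Therefore $\hat u$ is a continuation, and its wall shear is positive for $x>T$ by (6.3). ∎

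## References

[A] S. Angenent, The zero set of a solution of a parabolic equation, *J. Reine Angew. Math.* 390 (1988).

[CM] T. Colding and W. Minicozzi, Optimal bounds for ancient caloric functions, *Duke Math. J.* 170 (2021).

[DGIM] K. G. Duong, T.-E. Ghoul, S. Iyer and Y. Maekawa, Boundary-layer separation beyond the square-root law, arXiv:2610.01689.

[DM] A.-L. Dalibard and N. Masmoudi, Separation for the stationary Prandtl equation, *Publ. Math. IHÉS* 130 (2019).

[E] W. E, Boundary layer theory and the zero-viscosity limit of the Navier–Stokes equation, *Acta Math. Sin.* 16 (2000).

[FRS] A. Figalli, X. Ros-Oton and J. Serra, Generic regularity of free boundaries for the obstacle problem, *Publ. Math. IHÉS* 132 (2020).

[G] S. Goldstein, On laminar boundary-layer flow near a position of separation, *Quart. J. Mech. Appl. Math.* 1 (1948).

[IM] S. Iyer and N. Masmoudi, Reversal in the stationary Prandtl equations, arXiv:2203.02845; Higher regularity theory for a mixed-type parabolic equation, arXiv:2212.08735.

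[KM] S. Karlin and J. McGregor, Coincidence probabilities, *Pacific J. Math.* 9 (1959).

[L] G. Lieberman, *Second Order Parabolic Differential Equations*, World Scientific, 1996.

[MiS] N. Mizoguchi and Ph. Souplet, Complete classification of gradient blow-up and recovery of boundary condition for the viscous Hamilton–Jacobi equation, arXiv:2110.12934.

[MS] S. Matsui and T. Shirota, On separation points of solutions to Prandtl boundary layer problem, *Hokkaido Math. J.* 13 (1984).

[OS] O. Oleinik and V. Samokhin, *Mathematical Models in Boundary Layer Theory*, Chapman & Hall/CRC, 1999.

[Si] L. Simon, Schauder estimates by scaling, *Calc. Var. PDE* 5 (1997).

[SSK] K. Stewartson, F. T. Smith and K. Kaups, Marginal separation, *Stud. Appl. Math.* 67 (1982).

[St] K. Stewartson, On Goldstein's theory of laminar separation, *Quart. J. Mech. Appl. Math.* 11 (1958).

[SWZ] W. Shen, Y. Wang and Z. Zhang, Boundary layer separation and local behavior for the steady Prandtl equation, *Adv. Math.* 389 (2021).
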